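\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\Leb{\operatorname{Leb}}
\def\Jac{\operatorname{Jac}}
\def\Good{\operatorname{Good}}
\def\diam{\operatorname{diam}}
\def\rd{\,{\rm d}}

\begin{document}

\title{The Bernoulli property of Sinai--Ruelle--Bowen measures for typical flows}
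\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost every $C^k$ vector field on a closed manifold, $2\le k\le\infty$, has at most countably many ergodic SRB measures, and that each of them is Bernoullian. Singularities and zero Lyapunov exponents are allowed, and no mixing property is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Smooth deterministic flows can be isomorphic to completely random ones. Ornstein and Weiss \cite{OrW73} showed this for geodesic flows on hyperbolic surfaces, and Ratner \cite{Rat74} for mixing Anosov flows. Pesin \cite{Pes77} and Ledrappier \cite{Led84} treated hyperbolic smooth and SRB measures of diffeomorphisms; see the survey \cite{OrW91}. For flows with singularities, Luo and Yang \cite{LuY26} proved that a hyperbolic SRB measure is Bernoullian as soon as it is weakly mixing. Li and Liu \cite{LiL26} and Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY} then coded such flows, and deduced that hyperbolic equilibrium states are Bernoullian up to a period, extending \cite{LLS16}.

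All these results need hyperbolicity, and they fail without it. The product of a geodesic flow and a horocycle flow is mixing for the volume but is not Bernoullian. There are even smooth K-systems which are not Bernoullian \cite{Kat80,KRV18}. The positive results that allow zero exponents rest on a special structure or on a strong hypothesis, such as exponential mixing in the theorems of Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR24} and of Maldonado \cite{Mal25}. Whether typical smooth chaotic systems avoid zero exponents is a long-standing problem; see \cite{PeC10}. So the existing theory does not say whether the Bernoulli property is the rule for SRB measures.

In this paper we show that it is. For almost every vector field, both hypotheses of the theorem of Luo and Yang can be dropped.

Let $M$ be a closed smooth manifold, embedded in $\RR^N$. Let $X$ be a $C^2$ vector field on $M$, with flow $\varphi^t$ and time-one map $f=\varphi^1$. An invariant probability measure $\mu$ is an \emph{SRB measure} if almost every point has a positive Lyapunov exponent and the conditional measures of $\mu$ on unstable manifolds are absolutely continuous. It is \emph{Bernoullian} if $(f,\mu)$ is isomorphic to a Bernoulli scheme.

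To give a meaning to ``almost every'' we use an explicit random vector field. Let $\Pi_x$ be the orthogonal projection of $\RR^N$ onto $T_xM$, and let $e_1,\dots,e_N$ be the standard basis. Fix a smooth function $\chi:\RR^N\to[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For $j\ge1$ put $r_j={\rm e}^{-\sqrt j}$, and choose a maximal $r_j/4$-separated set $P_j\subset M$. Define
\begin{equation}\label{e.field}
Y^\omega=\sum_{j\ge1}Y_j,\qquad
Y_j(x)={\rm e}^{-30j}\sum_{p\in P_j}\sum_{l=1}^N\omega_{j,p,l}\;\chi\Big(\frac{x-p}{r_j}\Big)\,\Pi_xe_l .
\end{equation}
The coefficients $\omega_{j,p,l}$ are independent, with a common smooth density $\vartheta$ which is supported in $[-1,1]$ and positive at $0$. Since $\|Y_j\|_{C^k}\le C_k{\rm e}^{-30j}r_j^{-k}$, the series converges in $C^\infty$, uniformly in $\omega$.

\begin{theoremalph}\label{Thm:main}
Let $X_0$ be any $C^2$ vector field on $M$. For almost every $\omega$, the flow of $X=X_0+Y^\omega$ has at most countably many ergodic SRB measures, and each of them is Bernoullian.
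\end{theoremalph}

The law of $Y^\omega$ is a compactly supported measure on the space of $C^\infty$ vector fields, and $X_0$ is arbitrary. This is the sense of ``almost every'' introduced by Hunt, Sauer and Yorke \cite{HSY92}. In particular the conclusion holds for a dense set of $C^k$ vector fields, for each $2\le k\le\infty$. No domination or partial hyperbolicity is assumed, and one set of parameters works for all SRB measures at once.

\begin{corollaryalph}\label{Cor:main}
Let $X$ satisfy the conclusion of Theorem~\ref{Thm:main}.
\begin{enumerate}
\item Every SRB measure is a finite or countable convex combination of Bernoullian ones.
\item Every ergodic measure whose entropy is positive and equal to the sum of its positive Lyapunov exponents is Bernoullian.
\item Two ergodic SRB measures of such vector fields define isomorphic flows if and only if they have the same sum of positive exponents.
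\end{enumerate}
\end{corollaryalph}

The theorem does not assert that SRB measures exist, nor that they are hyperbolic, and it gives no rate of mixing.

The obstacle created by zero exponents is that two nearby unstable plaques need not be joined by stable manifolds. Their orbits, however, separate only subexponentially. Hence plaques which are matched at an exponentially small scale stay together for a long time. This idea is taken from \cite{DKR24}, where the matching comes from exponential mixing. Here we obtain it from the perturbation. The term $Y_j$ gives independent kicks to different orbits issued from a plaque, and a second moment estimate shows that the image of the plaque forgets a displacement slightly smaller than the kicks. Random perturbations and $L^2$ estimates were used to handle a neutral direction by Tsujii \cite{Tsu05}, for partially hyperbolic surface endomorphisms. In our setting there is no uniformity, and the measure of the orbits that are bad at a given scale tends to zero at an unknown rate. We therefore improve the matching one scale at a time, in such a way that each bad orbit is paid for at most twice.

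By a \emph{plaque partition} for $\mu$ we mean a measurable partition $\xi$ such that, for $\mu$-almost every $x$, the atom $\xi(x)$ is contained in $W^u(x)$ and contains a neighborhood of $x$ in $W^u(x)$. We write $\nu_x$ for the conditional measures. A \emph{coupling} of two probability measures is a measure on $M\times M$ having them as marginals.

\begin{Definition}\label{Def:coupling}
The vector field $X$ has the \emph{coupling property} if for every $\eta>0$ there are countably many families of probability measures on $M$ with the following properties. For every ergodic SRB measure $\mu$ and every plaque partition, $\nu_x$ belongs to one of the families for $\mu$-almost every $x$. For each family there are integers $n_k\to\infty$ such that any two members $\nu,\nu'$ satisfy:
\begin{enumerate}
\item[(C1)] for every $k$ there is a coupling of $\nu,\nu'$ under which $|f^{n_k}x-f^{n_k}x'|\le{\rm e}^{-k}$ with probability at least $1-\eta$;
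\item[(C2)] for every $\gamma>0$ and all large $n$ there is a coupling of $\nu,\nu'$ under which $\frac1n\sum_{i<n}|f^ix-f^ix'|\le\gamma$ with probability at least $1-\eta$.
\end{enumerate}
\end{Definition}

Theorem~\ref{Thm:main} is the combination of the next two statements.

\begin{Theorem}\label{Thm:typical}
For every $C^2$ vector field $X_0$ and almost every $\omega$, the field $X_0+Y^\omega$ has the coupling property.
\end{Theorem}

\begin{Theorem}\label{Thm:C-to-B}
A $C^2$ vector field with the coupling property has at most countably many ergodic SRB measures, and each of them is Bernoullian.
\end{Theorem}

\section{Pesin theory}\label{Sec:Pesin}

This section contains finite-time versions of the usual tools. We never use stable or center manifolds, and singularities play no special role.

\subsection{Conventions}

Fix $X_0$ and an integer $u\ge1$, which will be the unstable dimension. Let $X=X_0+Y^\omega$. Our estimates are made at a \emph{level} $j$, to which we attach the numbers
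$$\rho={\rm e}^{-j},\qquad r={\rm e}^{-\sqrt j},\qquad s=\rho^{25},\qquad K=\rho^{-\kappa}.$$
In this section $Z$ is either $X$ or $X-Y_j$. Its flow is $\psi^t$, and $g=\psi^1$. These vector fields are bounded in $C^2$, uniformly in $\omega$ and $j$. The letter $C$ denotes constants which depend only on $M,X_0,\chi,\vartheta$.

Every statement about level $j$ is meant for large $j$. Unless stated otherwise, the threshold depends only on $M,X_0,\chi,\vartheta$ and on the integer $q$ of Section~\ref{Sec:coupling}. In particular constants, powers of $j$ and $1/r$ are all smaller than $K$.

We write $a\prec b$, or $a=O_*(b)$, if $|a|\le K^cb$ for a numerical constant $c$ independent of $\kappa$. Only finitely many such estimates occur, and we fix $\kappa>0$ so small that $K^c\le\rho^{-1}$ in all of them. Thus $a\prec\rho^n$ implies $|a|\le\rho^{n-1}$. For example,
$$\|Y_j\|_{C^1}\prec\rho^{30}.$$
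For subspaces $E,F$ of $\RR^N$, let $\Pi_E$ be the orthogonal projection onto $E$, and put $\angle(E,F)=\|\Pi_E-\Pi_F\|$. For a submanifold $V$ of finite volume, $\Leb_V$ is the \emph{normalized} volume. The total mass of a measure $\pi$ is $|\pi|$.

\subsection{Tame orbits}

Let $y\in M$ and let $F\subset T_yM$ be a $u$-plane. Write $y_t=\psi^t(y)$ and $F_t=D\psi^t(F)$. The cocycle normal to $F$ is
$$Q^{t,\tau}=({\rm Id}-\Pi_{F_\tau})\circ D_{y_t}\psi^{\tau-t}\circ\Pi_{y_t}:\ \RR^N\to\RR^N .$$
It vanishes on $F_t$ and satisfies $Q^{t',\tau}Q^{t,t'}=Q^{t,\tau}$. We say that $(y,F)$ is \emph{$K_1$-tame} for $Z$ on $[0,m]$ if
$$\|D\psi^{a-b}|_{F_b}\|\le K_1,\qquad\|Q^{a,b}\|\le K_1\qquad\text{for all integers }0\le a\le b\le m.$$
The same bounds then hold for real times, with $CK_1$ in place of $K_1$.

\begin{Lemma}\label{Lem:tame}
Let $m\le K$, $K_1\in\{K,2K\}$ and $\delta,\theta\le\rho^{20}$. Let $(x,E)$ be $K_1$-tame for $X$ on $[0,m]$, with orbit $(x_t,E_t)$, and let $(y_t,F_t)$ be an orbit of $Z$. Assume that
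$$\|X-Z\|_{C^1}\le\delta,\qquad|x_i-y_i|\le\delta\quad(0\le i\le m),\qquad\angle(E,F)\le\theta .$$
Then:
\begin{enumerate}
\item $(y,F)$ is $2K_1$-tame for $Z$, and $\Jac(Dg^m|_F)=(1+O(\rho))\Jac(Df^m|_E)$;
\item $\angle(E_m,F_m)\prec\|Df^{-m}|_{E_m}\|\,\theta+\delta+\theta^2$;
\item with $Q$ the normal cocycle of $(y,F)$,
$$Q^{m,m}(x_m-y_m)=Q^{0,m}(x-y)+\int_0^mQ^{t,m}(X-Z)(y_t)\rd t+O_*(\delta^2).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose orthonormal frames of $T_{x_i}M$ whose first $u$ vectors span $E_i$, and orthonormal frames of $T_{y_i}M$ which are $C\delta$-close to them. In these frames
$$D_{x_i}f=\begin{pmatrix}a_i&b_i\\0&c_i\end{pmatrix},\qquad D_{y_i}g=D_{x_i}f+O(\delta).$$
Tameness says that products of consecutive $c_i$, and inverses of products of consecutive $a_i$, have norm at most $K_1$. The plane $F_i$ is the graph of a matrix $\Theta_i$, with $\|\Theta_0\|\le C(\theta+\delta)$. As long as $\Theta_i$ is small,
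$$\Theta_{i+1}=c_i\Theta_ia_i^{-1}+O(\delta+\|\Theta_i\|^2).$$
Iterating, we get
$$\|\Theta_i\|\le K_1\|\Theta_0\|\,\|Df^{-i}|_{E_i}\|+CK_1^2\sum_{l<i}(\delta+\|\Theta_l\|^2).$$
By induction $\|\Theta_i\|\prec\delta+\theta$ for all $i\le m$. Inserting this bound in the same inequality gives item 2.

In frames adapted to $F_i$, the diagonal blocks of $D_{y_i}g$ therefore differ from $a_i$ and $c_i$ by some $\varepsilon\prec\rho^{20}$. Expanding the products shows that they are bounded by $K_1(1+CK_1\varepsilon)^m\le2K_1$. The two Jacobians have ratio $1+O(m\varepsilon)$. This is item 1.

Finally put $w_i=x_i-y_i$. Taylor's formula and variation of constants give
$$w_{i+1}=D_{y_i}g\,\Pi_{y_i}w_i+\int_0^1D\psi^{1-t}\,(X-Z)(y_{i+t})\rd t+O(\delta^2).$$
Apply $Q^{i+1,m}$ and sum over $i$ to obtain item 3.
\end{proof}

\subsection{Local unstable manifolds}

We denote by $W^u(z)$ the Pesin unstable manifold of $z$ for $f$, by $d^u$ its intrinsic distance, by $B^u$ its balls, and by $E^u(x)$ its tangent space at $x$. The following is the unstable manifold theorem for the $C^2$ diffeomorphism $f$; see \cite{Pes76}, \cite[Chapter 7]{BaP07} and \cite[Section 2]{LeY85}. The last item holds because the exponents on $TM/E^u$ are nonpositive.

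\begin{Theorem}\label{Thm:Pesin}
Let $\mu$ be an ergodic measure of the flow with $u\ge1$ positive exponents. There is $\lambda>0$ such that, for every $\varepsilon>0$ and $\mu$-almost every $z$, there is $\ell\ge1$ with the following properties. For all integers $0\le a\le b$, with $\ell_b=\ell{\rm e}^{\varepsilon b}$:
\begin{itemize}
\item $B^u(f^bz,1/\ell_b)$ is a graph of slope at most $1/10$ over $E^u(f^bz)$, and $E^u$ is $\ell_b$-Lipschitz on it;
\item $f^{a-b}$ is $\ell_b{\rm e}^{-\lambda(b-a)}$-Lipschitz on this ball, for the distance $d^u$;
\item the normal cocycle of $(z,E^u(z))$ satisfies $\|Q^{a,b}\|\le\ell_b$.
\end{itemize}
\end{Theorem}

Call the ball $B^u(z,1/K)$ \emph{flat} if it has dimension $u$, is a graph of slope at most $1/10$ over $E^u(z)$, and $E^u$ is $K$-Lipschitz on it. Then $d^u$ is at most twice the Euclidean distance on $B^u(z,\rho)$. Moreover a point at distance at most $\rho^2$ from $B^u(z,\rho)$ has exactly one foot of a perpendicular on the flat ball within distance $\rho$. This foot is the nearest point, and the nearest point projection is locally $(1+\rho)$-Lipschitz there.

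\begin{Definition}
Let $m\le K$. A point $z$ is \emph{controlled on $[0,m]$} at level $j$ if $(z,E^u(z))$ is $K$-tame for $X$ and, for all integers $0\le a\le b\le m$, the ball $B^u(f^bz,1/K)$ is flat and $f^{a-b}$ is $K$-Lipschitz on it. A \emph{companion} of $z$ is a point $x$ with $f^mx\in B^u(f^mz,\rho^{26})$.
\end{Definition}

The orbit of a companion $x$ stays within $s$ of that of $z$ during $[0,m]$. By Lemma~\ref{Lem:tame} with $Z=X$, the pair $(x,E^u(x))$ is $2K$-tame. Taking $\varepsilon<\kappa/T$ in Theorem~\ref{Thm:Pesin}, we see that for every $T$,
\begin{equation}\label{e.controlled}
\mu\text{-almost every point is controlled on $[0,Tj]$ at level $j$, for all large $j$.}
\end{equation}

\subsection{Finite-time holonomy maps}

A \emph{disc at $(p,E)$} is a submanifold of $M$ of the form
$$\{p+e+\gamma(e):\ e\in E,\ |e|<s+\rho^{26}\},$$
where $\gamma$ takes values in $E^\perp$, $\gamma(0)=0$, $D\gamma(0)=0$ and ${\rm Lip}(D\gamma)\le K^2$. For every $u$-plane $E\subset T_pM$ there is such a disc $D(p,E)$, obtained by lifting a ball of $E$ to $M$ by the local inverse of $x\mapsto\Pi_p(x-p)$.

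Call $p$ a \emph{flat point} if $p\in B^u(z,s)$ for some flat ball centered at $z$. We then put $V(p)=B^u(p,s)$. This ball lies in a disc at $(p,E^u(p))$ contained in $W^u(p)$. All discs, and all balls $V(p)$, have the same volume up to a factor $1+O(\rho)$.

\begin{Lemma}\label{Lem:holonomy}
Let $p$ be a flat point, $V=V(p)$, and let $D$ be a disc at $(p_0,E_0)$ with $|p-p_0|\le2\rho^{33}$ and $\angle(E^u(p),E_0)\le2\rho^{25}$. Let $S\subset V$ be a Borel set of companions of points controlled on $[0,m]$, where $m\le K$. Then there is an injective Borel map $H:S\to D$ such that:
\begin{enumerate}
\item if $y=H(x)$, then $|\varphi^tx-\psi^ty|\le\rho^{29}$ for $t\in[0,m]$, and $f^mx-g^my$ is orthogonal to $E^u(f^mx)$;
\item $H_*(\Leb_V|_S)\le(1+C\rho)\Leb_D$.
\end{enumerate}
\end{Lemma}

Note that Lemma~\ref{Lem:tame} then applies to $(x,E^u(x))$ and $(y,T_yD)$, with $\delta=\rho^{29}$ and $\theta\prec\rho^{25}$.

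\begin{proof}
Let $x\in S$ and $x_i=f^ix$. Near $x_i$ use the coordinate $w=\Pi_{x_i}(y-x_i)$, and write $w=w^\parallel+w^\perp$ with $w^\parallel\in E^u(x_i)$. On $\{|w|\le\rho^{29}\}$ the map $g$ reads $w\mapsto D_{x_i}f\,w+h_i(w)$, where $|h_i(0)|\le C\rho^{30}$ and ${\rm Lip}(h_i)\le C\rho^{29}$. Near $x_0$ the disc $D$ is a graph $w^\perp=\gamma(w^\parallel)$ over $\{|w^\parallel|\le\rho^{29}\}$, with $|\gamma(0)|\le C\rho^{33}$ and ${\rm Lip}(\gamma)\prec\rho^{25}$. We look for a solution of
$$w_{i+1}=D_{x_i}f\,w_i+h_i(w_i),\qquad w_0^\perp=\gamma(w_0^\parallel),\qquad w_m^\parallel=0 .$$
If $\gamma$ and the $h_i$ are constant vectors, we solve for $w_i^\perp$ forwards and then for $w_i^\parallel$ backwards. Tameness gives $\max|w_i|\prec|\gamma|+\max|h_i|$. Hence the nonlinear problem is the fixed point problem of a contraction of $\{\max|w_i|\le\rho^{29}\}$, and its solution satisfies $\max|w_i|\prec\rho^{30}$. This defines $H(x)$ as the unique point of $D$ satisfying item 1. In particular $H$ is Borel.

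Suppose that $H(x)=H(x')=y$ and that $x$ is a companion of $z$. Then $|x_i-x'_i|\le2\rho^{29}$ for all $i\le m$. We claim that $d^u(x_i,x_i')\le4\rho^{29}$. This holds for $i=0$ because $x,x'\in V$. If it holds for $i$, then $d^u(x_{i+1},x'_{i+1})\le C\rho^{29}$, so both points lie in $B^u(f^{i+1}z,\rho)$, and the claim holds for $i+1$. Thus $x_m$ and $x_m'$ are both feet of perpendiculars from $g^my$ on the flat ball around $f^mz$. So $x=x'$.

On the image of the companions of $z$, the map $H^{-1}$ agrees with $f^{-m}\circ{\rm pr}\circ g^m$, where ${\rm pr}$ is the nearest point projection onto this flat ball. By Lemma~\ref{Lem:tame}, this locally Lipschitz map has Jacobian at most $1+C\rho$ at almost every point of that image. Countably many points $z$ suffice to cover $S$, so item 2 follows from the area formula.
\end{proof}

\subsection{SRB properties}

We use the following results of Ledrappier and Strelcyn \cite{LeS82} and of Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LeY85}.

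\begin{Theorem}\label{Thm:SRB}
An invariant measure with a positive exponent almost everywhere is SRB if and only if its entropy is the integral of the sum of its positive exponents. Let $\mu$ be an ergodic SRB measure. It has a plaque partition $\xi$ such that $f^{-1}\xi$ refines $\xi$. For any plaque partition and almost every $x$, the density of $\nu_x$ with respect to the volume of $W^u(x)$ is positive on $\xi(x)$, and its logarithm is locally Lipschitz.
\end{Theorem}

We also need to know that typical orbits do not come back quickly. Say that $x$ \emph{returns slowly at level $j$} if
$$|\varphi^tx-x|>3r\qquad\text{whenever }j^2r\le|t|\le j^2 .$$

\begin{Lemma}\label{Lem:return}
For an ergodic measure with positive entropy, almost every point returns slowly at all large levels.
\end{Lemma}

The proof is given in Appendix~\ref{App:return}.

\section{Proof of Theorem~\ref{Thm:typical}: the coupling property}\label{Sec:coupling}

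From now on $Z=X-Y_j$, unless stated otherwise. The point of this choice is that $Z$ is independent of $Y_j$.

At level $j$ fix a finite $\rho^{50}$-dense set of pairs $(p,E)$, with $E\subset T_pM$ a $u$-plane, and let $\cD_j$ be the family of the corresponding discs $D(p,E)$. Fix a finite $\rho^{50}$-dense subset $\cV_j$ of the ball of radius $\rho^{33}$ in $\RR^N$. Fix also a Borel partition of the set of pairs $(w,F)$, with $w\in\RR^N$, $|w|\le\rho^{32}$ and $F$ a $u$-plane of $\RR^N$, into \emph{cells} of diameter at most $\rho^{80}$. These choices do not depend on $\omega$. We can arrange that the number of triples (disc, vector, cell) is at most $\rho^{-c_1}$, for an integer $c_1$ depending only on $N$.

Let $\Lambda\ge1$ be such that all our flows have $C{\rm e}^{\Lambda|t|}$-Lipschitz time-$t$ maps. Let $q\ge1$ be an integer, and put
$$B=4(60N+c_1+4),\qquad m=Bqj,\qquad\delta_q=\frac1{4N\Lambda q}.$$
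We write $d^\psi_m(y,y')=\max_{0\le t\le m}|\psi^ty-\psi^ty'|$, and similarly for $\varphi$.

\subsection{Good orbits and the exceptional set}

Let $y_t=\psi^ty$. A time $t\in[1,m-1]$ is \emph{lonely} for $y$ if $|y_\tau-y_t|>2r$ for every $\tau\in[0,m]$ with $|\tau-t|\ge j^2r$. For $D\in\cD_j$, let $\Good(D)$ be the set of $y\in D$ such that:
\begin{enumerate}
\item[(G1)] $(y,T_yD)$ is $4K$-tame for $Z$ on $[0,m]$;
\item[(G2)] the lonely times of $y$ have Lebesgue measure at least $(1-\delta_q)m$;
\item[(G3)] $\Leb_D\{y':d_m^\psi(y,y')\le1/j\}\le{\rm e}^{-m/q}$.
\end{enumerate}
We say that $y'$ is \emph{separated from} $y$ if $y'$ has a lonely time $t$ such that $|y'_t-y_\tau|>2r$ for all $\tau\in[0,m]$.

\begin{Lemma}\label{Lem:separated}
For every $y\in D$, the points of $\Good(D)$ which are not separated from $y$ form a set of $\Leb_D$-measure at most ${\rm e}^{-m/(2q)}$.
\end{Lemma}

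\begin{proof}
Cut $[0,m]$ into blocks of length $b=\lfloor\sqrt j/(2\Lambda)\rfloor$, the last one being possibly shorter. Let $y'$ be a point of the set in question.

On a block containing a lonely time of $y'$, the orbit $y'_t$ stays within $Cr{\rm e}^{\Lambda b}\le C\sqrt r$ of $y_{t+\tau}$, for some $\tau\in[-m,m]$. Round $\tau$ to a multiple of $j^{-2}$. We see that on this block $y'_t$ stays within $1/(2j)$ of one of at most $3mj^2$ fixed orbit segments.

By (G2) there are at most $\delta_qm/b+1$ other blocks. On each of them $y'_t$ stays within $1/(2j)$ of one of $(Cj{\rm e}^{\Lambda b})^N$ fixed orbit segments. So our set is covered by at most
$$(6mj^2)^{m/b+1}\,(Cj{\rm e}^{\Lambda b})^{N(\delta_qm/b+1)}={\rm e}^{m/(4q)+o(m)}$$
sets of $d^\psi_m$-diameter at most $1/j$. By (G3), each of these sets which meets $\Good(D)$ has measure at most ${\rm e}^{-m/q}$.
\end{proof}

\begin{Lemma}\label{Lem:exceptional}
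There is a set $\cE_j\subset M$, which is a union of at most ${\rm e}^{2m/q}$ closed sets of $d^\varphi_m$-diameter at most $6/j$, with the following property. If $z\notin\cE_j$, $y\in D\in\cD_j$ and $|\varphi^tz-\psi^ty|\le1/j$ for all $t\in[0,m]$, then $y$ satisfies {\rm(G3)}.
\end{Lemma}

\begin{proof}
In each $D$ take a maximal family of points which violate (G3) and have mutual $d_m^\psi$-distances larger than $2/j$. Their balls of radius $1/j$ are disjoint, so the family has at most ${\rm e}^{m/q}$ elements. Let $\cE_j$ be the set of $z$ whose $\varphi$-orbit stays within $3/j$ of the $\psi$-orbit of one of these points during $[0,m]$. It remains to note that $\#\cD_j\le\rho^{-c_1}\le{\rm e}^{m/q}$.
\end{proof}

\subsection{The smoothing effect of the perturbation}

For $y\in\Good(D)$ let $Q_y$ be the normal cocycle of $(y,T_yD)$, let $F(y)=Dg^m(T_yD)$, and put
$$\Phi(y)=g^m(y)+\int_0^mQ_y^{t,m}\,Y_j(y_t)\rd t .$$
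This is a first order model for the endpoint of the orbit of $X$ which shadows $y$. If that orbit starts with an offset $v$, the model is $\Phi(y)+Q_y^{0,m}v$. The next proposition says that the offset is forgotten. It is the only place where randomness is used.

\begin{Proposition}\label{Pro:smoothing}
For almost every $\omega$ and all $u,q$, the following holds for all large $j$, with a threshold depending also on $\omega$. For every $D\in\cD_j$ and $v\in\cV_j$ there is a measure on $\Good(D)\times\Good(D)$, with both marginals at most $\Leb_D$ and mass at least $\Leb_D(\Good(D))-C\rho$, which is carried by pairs $(y,y')$ such that
$$|\Phi(y)-\Phi(y')-Q_{y'}^{0,m}v|\le3\rho^{40},\qquad\angle(F(y),F(y'))\le\rho^{80}.$$
\end{Proposition}

\begin{proof}
Fix $u,q,j$, and condition on all the coefficients outside level $j$. This fixes $Z$ and the sets $\Good(D)$, while $\Phi(y)$ is an affine function of the independent variables $\omega_{j,p,l}$. Let $\EE$ be the expectation over these variables.

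Fix $D$, $v$ and a cell. Let $S$ be the set of $y\in\Good(D)$ for which $(Q_y^{0,m}v,F(y))$ lies in this cell. As the cell varies, these sets partition $\Good(D)$, by (G1). Let $w$ be the first coordinate of a fixed point of the cell, and let $\alpha=\Phi_*(\Leb_D|_S)$.

\begin{Claim}
If $\zeta\in\RR^N$, $|\zeta|\le\rho^{-60}$ and $|\zeta\cdot w|\ge\rho$, then $\EE|\widehat\alpha(\zeta)|^2\le2\rho^{B/2}$.
\end{Claim}

\begin{proof}[Proof of the Claim]
We have
$$\EE|\widehat\alpha(\zeta)|^2=\iint_{S\times S}\EE\,{\rm e}^{{\rm i}\zeta\cdot(\Phi(y')-\Phi(y))}\rd\Leb_D(y)\rd\Leb_D(y').$$
By Lemma~\ref{Lem:separated}, the pairs for which $y'$ is not separated from $y$ contribute at most ${\rm e}^{-m/(2q)}=\rho^{B/2}$. Suppose that $y'$ is separated from $y$, at the lonely time $t$. Consider the linear forms $\zeta_\tau(e)=\zeta\cdot Q_{y'}^{\tau,m}e$ on $\RR^N$. Since $|Q_{y'}^{0,m}v-w|\le\rho^{80}$,
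$$\rho/2\le|\zeta\cdot Q_{y'}^{0,m}v|=|\zeta_t(Q_{y'}^{0,t}v)|\le CK\rho^{33}\|\zeta_t\| .$$
Thus $\rho^{-32}\prec\|\zeta_t\|$. Choose $l$ with $|\zeta_t(e_l)|\ge\|\zeta_t\|/\sqrt N$, and $p\in P_j$ with $|p-y'_t|\le r/4$.

The orbit segment of $y$ avoids the ball $B(p,r)$, so $\Phi(y)$ does not depend on $\omega_{j,p,l}$. The coefficient of this variable in $\zeta\cdot\Phi(y')$ is
$$A=\rho^{30}\int_0^m\chi\Big(\frac{y'_\tau-p}r\Big)\,\zeta_\tau(e_l)\rd\tau .$$
As $t$ is lonely, the integrand vanishes unless $|\tau-t|<j^2r$. For such $\tau$ we have $\zeta_\tau=\zeta_t\circ D_{y'_\tau}\psi^{t-\tau}\circ\Pi_{y'_\tau}$, whence $\|\zeta_\tau-\zeta_t\|\le Cj^2r\|\zeta_t\|$. So $\zeta_\tau(e_l)/\zeta_t(e_l)\ge1/2$. Moreover the factor $\chi$ equals $1$ when $|\tau-t|\le r/C$. Therefore $|A|\ge\rho^{30}r\|\zeta_t\|/C\ge\rho^{-1}$.

By independence, the expectation for the pair $(y,y')$ has modulus at most $|\widehat\vartheta(A)|$. This is less than $\rho^{B/2}$, because $\widehat\vartheta$ decays faster than any power.
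\end{proof}

Let $\phi$ be a smooth probability density supported in the unit ball of $\RR^N$. Let $G$ be the convolution of $\alpha$ with $\phi$ rescaled to size $\rho^{40}$. Choose a Schwartz function $k$ on $\RR$ with $\widehat k=1$ on $[-1,1]$, and average $G$ in the direction of $w$:
$$\widetilde G(x)=\int_\RR G(x-aw/\rho)\,k(a)\rd a .$$
Translating $\widetilde G$ by $w$ amounts to translating $k$ by $\rho$, so
$$\|\widetilde G-\widetilde G(\cdot-w)\|_{L^1}\le C\rho\Leb_D(S).$$
The function $G$ is supported in a fixed ball, and $|w|/\rho\le\rho$. Hence the $L^1$ norm of $\widetilde G$ outside a larger fixed ball is at most $C\rho\Leb_D(S)$. It follows that
\begin{equation}\label{e.translate}
\|G-G(\cdot-w)\|_{L^1}\le C\rho\Leb_D(S)+C\|G-\widetilde G\|_{L^\infty}.
\end{equation}
The Fourier transform of $G-\widetilde G$ is $\widehat\alpha(\zeta)\,\widehat\phi(\rho^{40}\zeta)\,(1-\widehat k(\zeta\cdot w/\rho))$, which vanishes when $|\zeta\cdot w|\le\rho$. By the Claim, the rapid decay of $\widehat\phi$ and the choice of $B$,
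$$\EE\|G-\widetilde G\|_{L^\infty}\le C\rho^{-60N}\rho^{B/4}+C\int_{|\zeta|>\rho^{-60}}|\widehat\phi(\rho^{40}\zeta)|\rd\zeta\le\rho^{c_1+3}.$$
By Markov's inequality, the sum of $\|G-\widetilde G\|_{L^\infty}$ over all triples (disc, vector, cell) exceeds $\rho$ with probability at most $\rho^2={\rm e}^{-2j}$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many $j$. There are countably many pairs $(u,q)$.

Consider a level at which the sum is at most $\rho$, and fix $D$ and $v$. Let $b$ be a random vector with density $\phi$. Then $G$ is the density of $\Phi(y)+\rho^{40}b$ when $y$ is distributed according to $\Leb_D|_S$, and $G(\cdot-w)$ is the density of $\Phi(y')+w+\rho^{40}b'$. Glue these two distributions along their common part. This gives a measure on $S\times S$ with marginals at most $\Leb_D|_S$ and mass $\Leb_D(S)-\frac12\|G-G(\cdot-w)\|_{L^1}$, carried by pairs with $|\Phi(y)-\Phi(y')-w|\le2\rho^{40}$. Sum over the cells and use \eqref{e.translate}.
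\end{proof}

In the rest of the section $\omega$ is fixed and satisfies Proposition~\ref{Pro:smoothing}. Thresholds for $j$ may depend on $\omega$.

\subsection{Regular points}

A point $z$ is \emph{$j$-good} if:
\begin{enumerate}
\item[(R1)] $z$ is controlled on $[0,m]$, and $f^{-m}$ is $\rho^{10}$-Lipschitz on $B^u(f^mz,1/K)$;
\item[(R2)] the times $t\in[0,m]$ at which $\varphi^tz$ does not return slowly at level $j$ have measure at most $\delta_qm/2$;
\item[(R3)] $z\notin\cE_j$.
\end{enumerate}
It is \emph{$j$-regular} if it is controlled on $[0,11m]$ and $f^nz$ is $j$-good for all integers $0\le n\le10m$. These notions depend on $u$ and $q$, but not on an invariant measure.

\begin{Proposition}\label{Pro:regular}
Let $\mu$ be an ergodic SRB measure of $X$ with unstable dimension $u$. If $q$ is large enough, then $\mu$-almost every point is $j$-regular for all large $j$, with a threshold depending on the point.
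\end{Proposition}

\begin{proof}
By Theorem~\ref{Thm:SRB}, $h=h_\mu(f)$ is positive. Let $\lambda$ be given by Theorem~\ref{Thm:Pesin}, and take $q\ge\max(11/\lambda,20/h)$. The control on $[0,11m]$ follows from \eqref{e.controlled}. Theorem~\ref{Thm:Pesin} also gives (R1) along the orbit, since $K{\rm e}^{-\lambda m}\le\rho^{10}$.

By Lemma~\ref{Lem:return} there is a set of measure larger than $1-\delta_q/30$ whose points return slowly at all levels above a fixed one. By Birkhoff's theorem, for almost every $z$ and all large $j$, the orbit of $z$ spends a time less than $\delta_qm/2$ outside this set during $[0,11m]$. This gives (R2).

For (R3), let $B_n(x,\varepsilon)$ be the Bowen balls of $f$. The local entropy of Brin and Katok \cite{BrK83} is invariant under the flow and has integral $h$, so it equals $h$ almost everywhere. Hence the increasing sets
$$\Gamma_l=\{x:\ \mu(B_n(x,1/l))\le{\rm e}^{-hn/2}\text{ for all }n\ge l\}$$
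cover a set of full measure. Fix $l$ and let $j$ be large. Let $U$ be one of the sets forming $\cE_j$, and let $0\le i\le m/2$. If $f^iU$ meets $\Gamma_l$ at $x$, then $f^iU\subset B_{\lfloor m/2\rfloor}(x,1/l)$. So $\mu(U\cap f^{-i}\Gamma_l)\le{\rm e}^{-hm/5}$. Therefore
$$\mu\{z:\ f^nz\in\cE_j\text{ and }f^{n+i}z\in\Gamma_l\text{ for some }n\le10m,\ i\le m/2\}\le11m^2{\rm e}^{2m/q-hm/5}.$$
This is summable in $j$, so almost every $z$ belongs to only finitely many of these sets, for each $l$. On the other hand, almost every $z$ visits some $\Gamma_l$ with a positive limit frequency. For large $j$, every interval $[n,n+m/2]$ with $n\le10m$ then contains a visit. Thus $f^nz\notin\cE_j$ for all $n\le10m$.
\end{proof}

\subsection{From one scale to the next}

Two points $p,p'$ of $u$-dimensional unstable manifolds are \emph{$j$-close} if
$$|p-p'|\le\rho^{33}\qquad\text{and}\qquad\angle(E^u(p),E^u(p'))\le\rho^{25}.$$
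Put $j^+=\lceil11j/10\rceil$.

\begin{Proposition}\label{Pro:step}
Let $p,p'$ be $j$-close flat points, $V=V(p)$ and $V'=V(p')$. Let $S\subset V$ and $S'\subset V'$ be Borel sets of companions of $j$-good points. Then there is a measure on $S\times S'$, with marginals at most $\Leb_V$ and $\Leb_{V'}$ and mass at least
$$1-\Leb_V(V\setminus S)-\Leb_{V'}(V'\setminus S')-C\rho,$$
which is carried by pairs $(x,x')$ such that $f^mx$ and $f^mx'$ are $j^+$-close.
\end{Proposition}

\begin{proof}
Choose $D=D(p_0,E_0)\in\cD_j$ with $(p_0,E_0)$ within $\rho^{50}$ of $(p,E^u(p))$, and $v\in\cV_j$ within $\rho^{50}$ of $p'-p$. Lemma~\ref{Lem:holonomy} gives maps $H:S\to D$ and $H':S'\to D$.

Their images lie in $\Good(D)$. Indeed, let $y=H(x)$, where $x$ is a companion of a $j$-good point $z$. Lemma~\ref{Lem:tame} gives (G1). The $\psi$-orbit of $y$ stays within $2s$ of the $\varphi$-orbit of $z$, and $4s<r$, $m\le j^2$. So (R2) gives (G2). Finally (R3) and Lemma~\ref{Lem:exceptional} give (G3).

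Next we locate the endpoints. Let $y=H(x)$ and $y'=H'(x')$. Up to errors $O_*(s^2)=O_*(\rho^{50})$, the sets $V$ and $D$ lie in $p_0+E_0$, and $V'$ lies in $p_0+v+E_0$. The tangent planes of $D$ make an angle $O_*(s)$ with $E_0$. Hence
$$x-y\in T_yD+O_*(\rho^{50}),\qquad x'-y'\in v+T_{y'}D+O_*(\rho^{50}).$$
By (R1) and item 2 of Lemma~\ref{Lem:tame},
\begin{equation}\label{e.angle}
\angle(E^u(f^mx),F(y))\prec\rho^{10}\rho^{25}+\rho^{29}+\rho^{50}\prec\rho^{29}.
\end{equation}
The vector $f^mx-g^my$ has length at most $\rho^{29}$, joins two points of $M$, and is orthogonal to $E^u(f^mx)$. By \eqref{e.angle} it differs from its image under $Q_y^{m,m}$ by $O_*(\rho^{58})$. The same is true for $x'$ and $y'$. Item 3 of Lemma~\ref{Lem:tame} now gives
$$f^mx=\Phi(y)+O_*(\rho^{50}),\qquad f^mx'=\Phi(y')+Q_{y'}^{0,m}v+O_*(\rho^{50}).$$
Suppose that $(y,y')$ satisfies the two inequalities of Proposition~\ref{Pro:smoothing}. Then $f^mx$ and $f^mx'$ are at distance at most $4\rho^{40}$, and their unstable spaces make an angle at most $3\rho^{28}$. Since $40>33\cdot\frac{11}{10}$ and $28>25\cdot\frac{11}{10}$, these points are $j^+$-close.

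It remains to count the mass. Let $\sigma$ be the measure given by Proposition~\ref{Pro:smoothing}. By Lemma~\ref{Lem:holonomy},
$$(1+C\rho)^{-1}H_*(\Leb_V|_S)=a\Leb_D,\qquad(1+C\rho)^{-1}H'_*(\Leb_{V'}|_{S'})=a'\Leb_D,$$
where $a$ and $a'$ take values in $[0,1]$ and vanish outside $\Good(D)$. The measure $a(y)a'(y')\sigma$ has marginals at most $a\Leb_D$ and $a'\Leb_D$. As $aa'\ge1-(1-a)-(1-a')$, its mass is at least
$$|\sigma|-\int_{\Good(D)}(2-a-a')\rd\Leb_D\ \ge\ \Leb_V(S)+\Leb_{V'}(S')-1-C\rho .$$
Pull it back by the injective map $H\times H'$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:typical}}

Fix $0<\eta<1/100$. We check Definition~\ref{Def:coupling} with $10\eta$ in place of $\eta$.

\subsubsection{The families}

For integers $u,q,l$, let $\cF(u,q,l)$ be the set of probability measures $\nu$, carried by one $u$-dimensional unstable manifold, such that:
\begin{enumerate}
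\item[(F1)] for every $T$, $\nu$-almost every point is controlled on $[0,Tj]$ at level $j$ for all large $j$;
\item[(F2)] there is a Borel subset $G$ of this manifold, with $\nu(G)>1-\eta$, such that every $z\in G$ is $j$-regular for all $j\ge l$, and $\nu$ has on $B^u(z,1/l)$ a positive density with $l$-Lipschitz logarithm.
\end{enumerate}
By \eqref{e.controlled}, Theorem~\ref{Thm:SRB} and Proposition~\ref{Pro:regular}, for any ergodic SRB measure and any plaque partition, almost every $\nu_x$ lies in one of these countably many sets.

Fix $u,q,l$. Choose $j_0\ge l$ large, depending only on $X,u,q,l,\eta$, and put $j_{k+1}=j_k^+$. Let $\rho_k,s_k,K_k,m_k$ be the quantities of level $j_k$. Put $n_0=0$ and $n_{k+1}=n_k+m_k$. Then $n_k\le10m_k$, and $\sum_k\rho_k$ is as small as we wish.

Lift each $\nu\in\cF(u,q,l)$ to the Grassmann bundle of $M$ by $x\mapsto(x,E^u(x))$. The probability measures on this bundle form a compact space. So we can divide $\cF(u,q,l)$ into finitely many families in which the lifts have mutual Prokhorov distances less than $\rho_0^{33}$. These are the families of Definition~\ref{Def:coupling}.

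Let $\nu,\nu'$ belong to the same family, with sets $G,G'$ as in (F2). Objects attached to $\nu'$ will carry a prime.

\subsubsection{Spreading a measure along the leaf}

On the leaf of $\nu$ put $d_k(x,\tilde x)=d^u(f^{n_k}x,f^{n_k}\tilde x)$, and
$$N_k=\{x:d_k(x,G)<s_k\},\qquad N_k^+=\{x:d_k(x,G)<2s_k\}.$$
The points of $f^{n_k}G$ are $j_k$-good, so (R1) gives $G\subset N_{k+1}^+\subset N_k\subset N_k^+$. Hence the sets $N_k^+\setminus N_{k+1}$ avoid $G$, and those whose indices have the same parity are disjoint. Therefore
\begin{equation}\label{e.twice}
\sum_{k\ge0}\nu(N_k^+\setminus N_{k+1})\le2\eta .
\end{equation}
This inequality replaces a tail estimate for Pesin blocks.

If $x\in N_k$, then $f^{n_k}x$ is a flat point at level $j_k$. Let $L_{k,x}$ be the image under $f^{-n_k}$ of the normalized volume on $V(f^{n_k}x)$. We claim that for every measure $\beta$ on $N_k$ and every $c>0$,
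\begin{equation}\label{e.spread}
\beta\le c\,\nu\quad\Longrightarrow\quad\int L_{k,x}\rd\beta(x)\le(1+C\rho_k)\,c\,\nu|_{N_k^+}.
\end{equation}
Indeed, let $z\in G$. It is controlled on $[0,n_k]$ at level $j_k$. By (F2) and item 1 of Lemma~\ref{Lem:tame} with $Z=X$, the density $\varrho$ of $f_*^{n_k}\nu$ is constant on $B^u(f^{n_k}z,3s_k)$ up to a factor $1+O(\rho_k)$. All balls of radius $s_k$ centered in this ball have the same volume up to such a factor. After applying $f^{n_k}$, the spread measure lives on $f^{n_k}N_k^+$. Its density at a point $\tilde p$ of this set is at most
$$c\int_{B^u(\tilde p,s_k)}\frac{\varrho(p)}{{\rm vol}\,B^u(p,s_k)}\rd p\le(1+C\rho_k)\,c\,\varrho(\tilde p).$$

\subsubsection{The induction and property (C1)}

Put $c_0^*=1$ and $c^*_{k+1}=(1+C\rho_k)c^*_k$, with $C$ as in \eqref{e.spread}. Then $c^*_k\le1+\eta$. We construct measures $\pi_k$ on $N_k\times N_k'$, of mass at most $1$ and with marginals at most $c^*_k\nu$ and $c^*_k\nu'$, which are carried by pairs whose images under $f^{n_k}$ are $j_k$-close.

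By Strassen's theorem \cite{Str65}, there is a coupling of $\nu,\nu'$ under which the two points are $j_0$-close with probability at least $1-\eta$. Let $\pi_0$ be its restriction to the $j_0$-close pairs in $G\times G'$. Then $|\pi_0|\ge1-3\eta$.

Given $\pi_k$ and a pair $(x,x')$ as above, apply Proposition~\ref{Pro:step} at level $j_k$ with
$$p=f^{n_k}x,\quad p'=f^{n_k}x',\quad S=V(p)\cap f^{n_k}N_{k+1},\quad S'=V(p')\cap f^{n_k}N'_{k+1}.$$
This is allowed: as $s_{k+1}\le\rho_k^{26}$, the points of $S$ and $S'$ are companions of points of $f^{n_k}G$ and $f^{n_k}G'$. The measure obtained depends measurably on $(x,x')$, since its construction involves only choices from finite sets and explicit Borel maps. Pull it back by $f^{n_k}\times f^{n_k}$ and integrate with respect to $\pi_k$. The result is $\pi_{k+1}$. By \eqref{e.spread} it has the required marginals, and
$$|\pi_{k+1}|\ge|\pi_k|-(1+\eta)\big[\nu(N_k^+\setminus N_{k+1})+\nu'(N_k'^{+}\setminus N'_{k+1})\big]-C\rho_k .$$
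By \eqref{e.twice} and the choice of $j_0$, we have $|\pi_k|\ge1-8\eta$ for every $k$. The measure $\pi_k/(1+\eta)$ has marginals at most $\nu$ and $\nu'$, so it can be completed to a coupling. This proves (C1).

\subsubsection{Property (C2)}

Let $0<\gamma<1$ and let $n$ be large. Take the largest $k$ with $n_k\le\gamma n$. Then $n<n_{k+1}/\gamma\le Tj_k$, where $T=11Bq/\gamma$. By (F1), the set $A_n$ of points which are controlled on $[0,n]$ at level $j_k$ satisfies $\nu(A_n)\to1$ as $n\to\infty$.

For a pair $(x,x')$ carried by $\pi_k$, put $p=f^{n_k}x$ and $p'=f^{n_k}x'$. Apply Lemma~\ref{Lem:holonomy} at level $j_k$, now with $Z=X$ and the time interval $[0,n-n_k]$. Take $S=V(p)\cap f^{n_k}A_n$, and take for $D$ the disc of $W^u(p')$ which contains $V(p')$. Consider the image of $\Leb_{V(p)}|_S$ on the graph of $H$. Discard the part lying over $D\setminus V(p')$, and divide by $1+C\rho_k$. We get a measure with marginals at most $\Leb_{V(p)}$ and $\Leb_{V(p')}$ and mass at least $\Leb_{V(p)}(S)-C\rho_k$. It is carried by pairs whose orbits stay within $\rho_k^{29}$ of each other for a time $n-n_k$.

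Pull this measure back by $f^{n_k}\times f^{n_k}$ and integrate with respect to $\pi_k$. By \eqref{e.spread}, the result has marginals at most $(1+\eta)\nu$ and $(1+\eta)\nu'$. Its mass is at least
$$|\pi_k|-(1+\eta)(1-\nu(A_n))-C\rho_k\ge1-9\eta .$$
It is carried by pairs with $\frac1n\sum_{i<n}|f^ix-f^ix'|\le\gamma\diam M+\rho_k^{29}$. Divide it by $1+\eta$ and complete it to a coupling. Since $\gamma$ is arbitrary, this proves (C2), and Theorem~\ref{Thm:typical}. \qed

\section{Proof of Theorem~\ref{Thm:C-to-B}: the Bernoulli property}

Let $X$ have the coupling property and let $\mu$ be an ergodic SRB measure. Given a plaque partition and $\eta>0$, one of the countably many families contains $\nu_x$ for all $x$ in a set $A_\eta$ of positive outer measure. Then $A_\eta\times A_\eta$ meets every set of full $\mu\times\mu$-measure.

\subsection{Weak mixing}

\begin{Proposition}\label{Pro:weak-mixing}
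The measure $\mu$ is weakly mixing.
\end{Proposition}

\begin{proof}
Otherwise there are $a\ne0$ and a measurable function $F$ of modulus one with $F\circ\varphi^t={\rm e}^{{\rm i}at}F$ almost everywhere, for each $t$. The distribution of $F$ is invariant under rotations, so $F(x)\ne F(x')$ for $\mu\times\mu$-almost every pair. By Lusin's theorem, $F$ is continuous on compact sets $\Gamma_i$ with $\mu(\Gamma_i)\to1$.

Fix a plaque partition. Choose $x$ according to $\mu$, and then $y$ according to $\nu_x$. Both points have distribution $\mu$, and $|f^{-n}x-f^{-n}y|\to0$. So $|F(x)-F(y)|=|F(f^{-n}x)-F(f^{-n}y)|$ tends to zero in probability. Hence, for almost every $x$, we have $F=F(x)$ $\nu_x$-almost everywhere.

Take $\eta=1/10$, and let $(n_k)$ be the sequence attached to the family which defines $A_\eta$. By Fatou's lemma and the invariance of $\mu$,
$$\iint\liminf_{k\to\infty}\big[\nu_x(M\setminus f^{-n_k}\Gamma_i)+\nu_{x'}(M\setminus f^{-n_k}\Gamma_i)\big]\rd\mu(x)\rd\mu(x')\le2\mu(M\setminus\Gamma_i).$$
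So for almost every pair there is an $i$ for which this lower limit is less than $1/2$. Choose $(x,x')\in A_\eta\times A_\eta$ having all the almost sure properties above. By (C1), for infinitely many $k$ there are points $y,y'$ such that $f^{n_k}y$ and $f^{n_k}y'$ lie in $\Gamma_i$, are at distance at most ${\rm e}^{-k}$, and satisfy
$$F(f^{n_k}y)={\rm e}^{{\rm i}an_k}F(x),\qquad F(f^{n_k}y')={\rm e}^{{\rm i}an_k}F(x').$$
Since $F$ is uniformly continuous on $\Gamma_i$, we get $F(x)=F(x')$. This is a contradiction.
\end{proof}

In particular $f$ is ergodic for $\mu$, and $f\times f$ is ergodic for $\mu\times\mu$.

\subsection{Very weak Bernoulli partitions}

Let $\cP$ be a finite partition. For probability measures $\alpha,\beta$ on $M$, let $\bar d_n(\alpha,\beta)$ be the infimum, over their couplings, of the expected proportion of times $0\le i<n$ with $\cP(f^ix)\ne\cP(f^ix')$. The partition is \emph{very weak Bernoulli} if for every $\varepsilon>0$ there is $n$ such that
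$$\sum_{A\in f\cP\vee\dots\vee f^k\cP}\mu(A)\,\bar d_n(\mu(\cdot\,|A),\mu)<\varepsilon\qquad\text{for all }k\ge1 .$$

\begin{Theorem}[Ornstein \cite{Orn74}]\label{Thm:Ornstein}
If $(f,\mu)$ has an increasing sequence of very weak Bernoulli partitions which generates the $\sigma$-algebra, then it is Bernoullian.
\end{Theorem}

By \cite[Proposition 3.2]{LeS82}, there is an increasing sequence of finite partitions, with diameters tending to zero, each of which satisfies
\begin{equation}\label{e.boundary}
\sum_{n\ge1}\mu\big(B(\partial\cP,{\rm e}^{-\lambda n})\big)<\infty\qquad\text{for every }\lambda>0 .
\end{equation}
So the next proposition shows that $\mu$ is Bernoullian.

\begin{Proposition}
A finite partition $\cP$ satisfying \eqref{e.boundary} is very weak Bernoulli.
\end{Proposition}

\begin{proof}
Let $\xi_0$ be a plaque partition refined by $f^{-1}\xi_0$, and put $\xi=\xi_0\vee\bigvee_{i\ge1}f^i\cP$. By \eqref{e.boundary}, the Borel--Cantelli lemma and the backward contraction of local unstable manifolds, $\xi$ is a plaque partition. It is refined by $f^{-1}\xi$, so its conditional measures satisfy
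\begin{equation}\label{e.markov}
f_*\nu_x=\int\nu_{fy}\rd\nu_x(y).
\end{equation}
Let $w_n(\alpha,\beta)$ be the infimum, over couplings of $\alpha$ and $\beta$, of the expectation of $\frac1n\sum_{i<n}|f^ix-f^ix'|$. This quantity is jointly convex, and $w_n(\alpha,\beta)\le w_n(f_*\alpha,f_*\beta)+\diam M/n$. Put
$$\Delta(x,x')=\limsup_{n\to\infty}w_n(\nu_x,\nu_{x'}).$$
By \eqref{e.markov}, convexity and Fatou's lemma,
$$\Delta(x,x')\le\iint\Delta(fy,fy')\rd\nu_x(y)\rd\nu_{x'}(y').$$
The right side is the conditional expectation of $\Delta\circ(f\times f)$ with respect to $\xi\times\xi$. Both sides have the same integral, so they are equal almost everywhere. Thus the conditional expectation of $\Delta\circ(f\times f)$ has the same $L^2$ norm as this function itself, and therefore coincides with it. We conclude that $\Delta\circ(f\times f)=\Delta$. By Proposition~\ref{Pro:weak-mixing}, $\Delta$ is almost everywhere constant.

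By (C2), $\Delta\le\eta\diam M$ on $A_\eta\times A_\eta$. As $\eta$ is arbitrary, the constant is zero. By convexity and dominated convergence,
$$\int w_n(\nu_x,\mu)\rd\mu(x)\le\iint w_n(\nu_x,\nu_{x'})\rd\mu(x)\rd\mu(x')\longrightarrow0 .$$
If two points at distance less than $\varepsilon$ lie in different atoms of $\cP$, then both are within $C\varepsilon$ of $\partial\cP$. Hence
$$\bar d_n(\nu_x,\mu)\le w_n(\nu_x,\mu)/\varepsilon+\mu(B(\partial\cP,C\varepsilon)).$$
Letting $n\to\infty$ and then $\varepsilon\to0$, we obtain $\int\bar d_n(\nu_x,\mu)\rd\mu(x)\to0$. Finally, $\xi$ refines $f\cP\vee\dots\vee f^k\cP$ for every $k$. By convexity, this integral bounds the sum in the definition of a very weak Bernoulli partition.
\end{proof}

\subsection{Countability and the proof of Corollary~\ref{Cor:main}}

Take $\eta=1/10$. For each ergodic SRB measure $\mu$, choose a conditional measure $\nu$ which belongs to one of the families and is carried by points that are generic for $(f,\mu)$. Suppose that $\mu$ and $\mu'$ give measures $\nu$ and $\nu'$ in the same family. Let $F$ be a $1$-Lipschitz function and let $\gamma>0$. For large $n$, the $n$-th Birkhoff average of $F$ is within $\gamma$ of $\int F\rd\mu$ with $\nu$-probability at least $9/10$, and likewise for $\mu'$ and $\nu'$. Together with (C2), this gives $|\int F\rd\mu-\int F\rd\mu'|\le3\gamma$. So $\mu=\mu'$. There are countably many families, and hence at most countably many ergodic SRB measures. This completes the proof of Theorem~\ref{Thm:C-to-B}, and of Theorem~\ref{Thm:main}. \qed

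\begin{proof}[Proof of Corollary~\ref{Cor:main}]
By Theorem~\ref{Thm:SRB} and Ruelle's inequality, almost every ergodic component of an SRB measure satisfies the entropy formula, and so is an SRB measure. This gives item 1. Item 2 follows directly from Theorem~\ref{Thm:SRB}. Item 3 follows from the entropy formula and from Ornstein's theorem that Bernoulli flows are classified by their entropy \cite{Orn74}.
\end{proof}

\appendix

\section{Slow returns}\label{App:return}

\begin{proof}[Proof of Lemma~\ref{Lem:return}]
Let $\mu$ be ergodic with positive entropy. Almost every $x$ is neither fixed nor periodic. For such $x$ and any $t_0$, the ratio $|\varphi^tx-x|/|t|$ is bounded below on $0<|t|\le t_0$. So the required inequality holds for $j^2r\le|t|\le t_0$ when $j$ is large. We now treat large negative times. Large positive times are treated by reversing the flow, which preserves the hypothesis.

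Fix a plaque partition. The map $\varphi^\tau$ is ergodic for all but countably many $\tau$. Apply to such a map the entropy formula of Ledrappier and Young \cite[Theorem C]{LeY85b}. Since the entropy is positive, the conditional measures on unstable manifolds have positive pointwise dimension. Moreover $X(x)\notin E^u(x)$ almost everywhere, because $|D\varphi^{-t}X(x)|=|X(\varphi^{-t}x)|$ does not tend to zero, by recurrence.

It follows that almost every conditional measure $\nu$ is carried by countably many sets $\Gamma$, each contained in a small disc $U$ of the leaf, for which there are positive constants $a,c,\tau_0,t_0$ such that:
\begin{itemize}
\item $\nu(B^u(x,\varepsilon))\le\varepsilon^a$ for all $x\in\Gamma$ and $\varepsilon\le c$;
\item $|\varphi^\tau x-x'|\ge c|x-x'|\ge c\,d^u(x,x')/2$ for all $x,x'\in U$ and $|\tau|\le\tau_0$;
\item $|\varphi^{-t}x-\varphi^{-t}x'|\le\frac c2|x-x'|$ for all $x,x'\in U$ and $t\ge t_0$.
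\end{itemize}
Let $I\subset[t_0,\infty)$ be an interval of length $\tau_0$. Suppose that $x,x'\in\Gamma$ and $t,t'\in I$ satisfy $|\varphi^{-t}x-x|\le3r$ and $|\varphi^{-t'}x'-x'|\le3r$. Then
\begin{align*}
c|x-x'|&\le|\varphi^{t-t'}x-\varphi^{-t'}x|+|\varphi^{-t'}x-\varphi^{-t'}x'|+|\varphi^{-t'}x'-x'|\\
&\le C'r+\tfrac c2|x-x'|,
\end{align*}
where $C'$ does not depend on $I$ or $j$. So the points of $\Gamma$ with such a return at a time in $I$ lie in a ball of radius $4C'r/c$ centered in $\Gamma$. Consequently the points of $\Gamma$ with such a return at a time in $[t_0,j^2]$ have $\nu$-measure $O(j^2{\rm e}^{-a\sqrt j})$. This is summable in $j$, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\end{document}
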